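\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}{\langle\nabla\rangle}
\newcommand{\ulin}{u_{\mathrm{lin}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

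\title[Wave operators for the cubic-quintic NLS]{Wave operators in the energy space for the cubic-quintic NLS with non-vanishing boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the final-state problem for the three-dimensional cubic-quintic NLS with non-vanishing boundary conditions has exactly one finite-energy solution for every scattering state in the linearized energy space. The state may be of any size and the energy need not be coercive. The resulting wave operator is a homeomorphism onto an open subset of the energy space. In particular, all small data scatter, without weights or symmetry. The same results hold for the Gross--Pitaevskii equation.

The proof combines a normal form adapted to the gauge symmetry with Bejenaru's trilinear restriction theorem.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger equation
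\begin{equation}\label{NLS}
(i\partial_t+\Delta)\psi=(\gamma q+\beta q^2)\psi,\qquad q:=|\psi|^2-1,\qquad (t,x)\in\R\times\R^3,
\end{equation}
with $\psi\to1$ as $|x|\to\infty$. Throughout, $\gamma>0$ and $\beta\geq0$. The choice $\beta=1$, $\gamma\in(0,1)$ is the cubic-quintic model as normalized by Killip, Murphy, and Visan \cite{KMV}. The choice $\beta=0$, $\gamma=1$ is the Gross--Pitaevskii equation. Both describe disturbances of a quantum fluid at rest.

We write $\psi=1+u$ and $u=u_1+iu_2$, so that $q=q(u)=2u_1+|u|^2$, and we also refer to $u$ as a solution to \eqref{NLS}. The conserved energy is
\[
E(u)=\int_{\R^3}\tfrac12|\nabla u|^2+\tfrac\gamma4q^2+\tfrac\beta6q^3\,dx .
\]
It is not coercive when $\gamma<\frac23\beta$. As in \cite{KMV}, the energy space is
\[
\E=\{u\in\dot H^1(\R^3):q(u)\in L^2\},\qquad d_\E(u,v)^2=\|u-v\|_{\dot H^1}^2+\|q(u)-q(v)\|_{L^2}^2 .
\]

The linearization about $u=0$ is diagonalized by the operators
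\[
\jb=\sqrt{2\gamma-\Delta},\qquad U=|\nabla|\jb^{-1},\qquad H=|\nabla|\jb,\qquad Vu=u_1+iUu_2 .
\]
Its energy space is $\HH:=H^1_{\rm real}+i\dot H^1_{\rm real}=V^{-1}H^1$, and its solution with data $u_+\in\HH$ is
\[
\ulin(t)=V^{-1}e^{-itH}Vu_+ .
\]
Our main result is the following.

\begin{theorem}\label{T1}
Let $\gamma>0$ and $\beta\geq0$. For every $u_+\in\HH$ there is exactly one global solution $u\in C(\R;\E)$ to \eqref{NLS} such that
\begin{equation}\label{scat1}
\lim_{t\to\infty}\|u(t)-\ulin(t)\|_{\dot H^1}=0 .
\end{equation}
This solution also satisfies
\begin{equation}\label{scat2}
\lim_{t\to\infty}d_\E\bigl(u(t),\,\ulin(t)-\gamma\jb^{-2}|\ulin(t)|^2\bigr)=0 .
\end{equation}
\end{theorem}

\begin{remark}
For $\beta=1$, \cite[Theorem~1.1]{KMV} gives a solution obeying \eqref{scat1} and \eqref{scat2} when $\gamma\in[\frac23,1)$, and when $\gamma\in(0,\frac23)$ and $u_+$ is small. It makes no uniqueness claim. Theorem~\ref{T1} removes the smallness hypothesis and adds uniqueness. The uniqueness is unconditional: competitors are not required to obey a space-time bound, a rate of convergence, or even \eqref{scat2}.
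\end{remark}

Let us review the earlier work. Gustafson, Nakanishi, and Tsai \cite{GNT3} constructed solutions to the Gross--Pitaevskii equation with arbitrary final states in the energy space, building on a compactness method of Nakanishi \cite{Nak}. The existence theorem of \cite{KMV} extends this approach to the energy-critical setting. Compactness does not give uniqueness. That was known for final states with additional decay, within a class of decaying solutions; see \cite{GNT2} and \cite[Theorem~1.3]{KMV}. Nakanishi and Yamamoto \cite{NY} proved almost sure uniqueness for the Gross--Pitaevskii equation with randomized final states, in a time-weighted Strichartz class. They record the deterministic problem as open.

For the initial-value problem, scattering was proved for small data in weighted spaces in \cite{GNT3,KMV2}. Guo, Hani, and Nakanishi \cite{GHN} treated small Gross--Pitaevskii data in the energy space that are radial or have additional angular regularity.

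The common obstacle is that quadratic terms in three dimensions lie beyond the reach of Strichartz estimates for $L^2$-based data. Our starting point is that three resonant waves for the dispersion relation $H$ are always transversal. This brings into play the trilinear restriction theorem of Bejenaru \cite{Bej}, which uses curvature to go below the exponent $p=1$ of Bennett, Carbery, and Tao \cite{BCT}. The closest work in method is that of Bejenaru, Borges, and Chan \cite{BBC}, who develop a transference theory for the trilinear estimate and apply it to a quadratic NLS in three dimensions. We claim no priority for this use of trilinear restriction. The transference needed here is proved in Corollary~\ref{C:vector}.

Equation \eqref{NLS} presents three further difficulties. First, transversality degenerates at low frequency, where $H$ resembles the wave dispersion relation. We find an anisotropic rescaling that makes the geometry uniform in all frequency regimes.

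Second, the action of a free wave of frequency $L$ on a wave of much higher frequency is scale-invariant as $L\to0$. Estimating each $L$ separately would require $\ell^1$ summability of the dyadic pieces of $u_+$, which the energy does not provide. We gain summability from the fact that waves with different velocities resonate with nearly disjoint cones of low frequencies.

Third, the normal forms of \cite{GNT3,KMV} leave cubic terms such as $u_1u_2^2$, in which $u_2$ has poor decay. These terms arise because $\psi$ is locally close to a rotated vacuum $e^{i\vartheta}$. We use a normal form that diagonalizes the linearization about all these vacua at once. Every nonlinear term then contains at least two factors of $q$ or $\nabla u$.

By Theorem~\ref{T1}, the wave operator $W_+:\HH\to\E$, $u_+\mapsto u(0)$, is well defined. Our second result describes it.

\begin{theorem}\label{T2}
The map $W_+$ is a homeomorphism of $\HH$ onto an open subset of $\E$ containing $0$. In particular, there is $\delta>0$ so that every solution with $d_\E(u(0),0)<\delta$ obeys \eqref{scat1} and \eqref{scat2} for some $u_+\in\HH$.
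\end{theorem}

\begin{remark}
Time reversal gives the same results as $t\to-\infty$. For both physical models, $W_+$ is not onto, because there are finite-energy traveling waves \cite{Maris}. We do not determine its range. In particular, we do not address scattering up to the least energy of such waves.
\end{remark}

Section~\ref{S:not} fixes notation and collects tools. Section~\ref{S:gwp} proves global well-posedness in $\E$ without coercivity. The trilinear estimates occupy Section~\ref{S:tri} and the normal form Section~\ref{S:nf}. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S:T1} and~\ref{S:T2}.

\section{Notation and useful lemmas}\label{S:not}

\subsection{Some notation}
Rescaling space and time, we assume from now on that $\gamma=\frac12$. Implicit constants may depend on $\beta$. We regard $H$ and $U$ also as functions of $\xi$ or of $r=|\xi|$. With $\langle r\rangle=\sqrt{1+r^2}$,
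\[
H(r)=r\langle r\rangle,\qquad H'(r)\sim\langle r\rangle,\qquad H''(r)\sim U(r),\qquad |\partial^\alpha H(\xi)|\lesssim_\alpha H(\xi)|\xi|^{-|\alpha|}.
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $f^\pm$ for either $f$ or $\bar f$. The sharp Fourier projection onto a set $S$ is $P_S$. For $N\in2^{\mathbb Z}$, the projection onto $\{N\leq|\xi|<2N\}$ is $P_N$. We reserve $P$ for a smooth radial cutoff to $|\xi|\leq2$ that equals one on $|\xi|\leq1$. All Mikhlin multipliers below are smooth away from the origin.

\subsection{Basic harmonic analysis}
For a hypersurface $\Sigma_j\subset\R^4$, let $\mathsf n_j$ be its unit normal, $\mathsf S_j$ its shape operator, and $\mathsf E_jf(x)=\int_{\Sigma_j}e^{ix\cdot\omega}f(\omega)\,d\sigma(\omega)$.

\begin{theorem}[{\cite[Theorem~1.2]{Bej}} with $n=4$]\label{T:Bej}
Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\R^4$ be hypersurfaces of small diameter, given by parametrizations with bounded derivatives and area element comparable to one. Suppose that for some $\nu>0$ and every choice of one point on each surface,
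\[
|\mathsf n_1\wedge\mathsf n_2\wedge\mathsf n_3|\geq\nu\quad\text{and}\quad|\mathsf n_1\wedge\mathsf n_2\wedge\mathsf n_3\wedge\mathsf S_je|\geq\nu\quad(j=1,2,3),
\]
where $e$ is a unit vector orthogonal to the three normals. Then for $p>\frac{14}{15}$,
\[
\Bigl\|\prod_{j=1}^3\mathsf E_jf_j\Bigr\|_{L^p(\R^4)}\leq C\prod_{j=1}^3\|f_j\|_{L^2(\Sigma_j)}.
\]
\end{theorem}

The hypotheses in \cite{Bej} are quantitative: $C$ depends on $p$, on $\nu$, and on the bounds for the parametrizations. We use the theorem in this uniform form. Given transversality, the second hypothesis is a lower bound on $|e\cdot\mathsf S_je|$.

Fix $p_0=\frac{20}{21}$, $r_0=2/p_0>2$, and $s_0=r_0'<2$. The next result uses randomization, a familiar device for passing to atomic spaces; compare \cite{Candy}.

\begin{corollary}\label{C:vector}
Under the hypotheses of Theorem~\ref{T:Bej}, finite families $f_{j,k}$ obey
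\[
\int_{\R^4}\prod_{j=1}^3\sup_k|\mathsf E_jf_{j,k}|\,dx\lesssim\prod_{j=1}^3\|f_{j,k}\|_{\ell^{r_0}_kL^{s_0}(\Sigma_j)} .
\]
\end{corollary}

\begin{proof}
Choose measurable indices $k_j(x)$ attaining the suprema, and consider the trilinear operator $\prod_j\mathsf E_jf_{j,k_j(x)}(x)$. It clearly maps $(\ell^\infty L^1)^3$ to $L^\infty$. Apply Theorem~\ref{T:Bej} to $\sum_k\pm f_{j,k}$ with independent random signs and use Khintchine's inequality. This bounds $\prod_j(\sum_k|\mathsf E_jf_{j,k}|^2)^{1/2}$ in $L^{p_0}$, so our operator maps $(\ell^2L^2)^3$ to $L^{p_0}$.

Now interpolate, with weight $p_0$ on the latter bound. The fact that $p_0<1$ causes no trouble. Indeed, let $F(z,x)$ be the usual analytic family, normalized so that $\|F(iy,\cdot)\|_{L^{p_0}}\lesssim1$ and $|F(1+iy,x)|\lesssim1$. Subharmonicity of $\log|F|$ and Jensen's inequality give $|F(1-p_0,x)|\lesssim\int|F(iy,x)|^{p_0}\,d\omega(y)$ for a fixed probability measure $\omega$. It remains to integrate in $x$.
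\end{proof}

The following inequality is known from refinements of the Strichartz estimate; see \cite{BV} and the references there.

\begin{lemma}\label{L:MB}
Let $1\leq s<2<r<\infty$ and $c>0$. For each $L$ in a set of dyadic numbers, let $\mathcal S_L$ be a family of sets of measure $O(\mathsf m_L)$ with uniformly bounded overlap, where $\mathsf m_L\sim cL^3$. Then, uniformly in $c$,
\[
\sum_L\sum_{S\in\mathcal S_L}\bigl(\mathsf m_L^{\frac12-\frac1s}\|F\|_{L^s(S)}\bigr)^r\lesssim\|F\|_2^r .
\]
\end{lemma}

\begin{proof}
Let $\|F\|_2=1$, and for each $L$ split $F$ at height $\mathsf m_L^{-1/2}$. As $\ell^s\subset\ell^r$, the large values contribute at most a constant times
\[
\Bigl(\int|F|^s\sum_{\mathsf m_L>|F|^{-2}}\mathsf m_L^{\frac s2-1}\Bigr)^{r/s}\lesssim1 .
\]
By H\"older, the small values contribute $O\bigl(\int|F|^r\sum_{\mathsf m_L\leq|F|^{-2}}\mathsf m_L^{r/2-1}\bigr)=O(1)$.
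\end{proof}

\subsection{Linear and bilinear estimates}
The group $e^{-itH}$ obeys the same dispersive and Strichartz estimates as $e^{it\Delta}$; see \cite{GNT1} and \cite[Section~2.3]{KMV}. In particular,
\begin{equation}\label{Str}
\|e^{-itH}f\|_{L^2_tL^6_x\cap L^{8/3}_tL^4_x}\lesssim\|f\|_2 .
\end{equation}

A \emph{step wave} is a finite sum $w=\sum_k1_{I_k}(t)e^{-itH}f_k$ with disjoint intervals $I_k$. We write $\|w\|_{\ell^r}=(\sum_k\|f_k\|_2^r)^{1/r}$. We call $w$ \emph{free} if there is just one interval, namely $\R$. By \eqref{Str},
\begin{equation}\label{Str2}
\|w\|_{L^2_tL^6_x}\lesssim\|w\|_{\ell^2},\qquad\|w\|_{L^{8/3}_tL^4_x}\lesssim\|w\|_{\ell^{8/3}} .
\end{equation}

Let $\chi\in\mathcal S(\R)$ have integral one and Fourier support in $[-1,1]$. Define $M_\omega w$ by convolving $e^{itH}w$ in time with $\omega\chi(\omega t)$ and then applying $e^{-itH}$. Thus $M_\omega w$ is a superposition of step waves with the same $f_k$ and translated intervals, and $M_\omega w=w$ if $w$ is free. Translating an interval by $h$ changes it on a set of measure at most $2|h|$. Hence
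\begin{equation}\label{mod}
\|w-M_\omega w\|_{L^p_tL^2_x}\lesssim\omega^{-1/p}\|w\|_{\ell^p}\qquad(p=2,4).
\end{equation}

\begin{lemma}\label{L:bil}
Let $L\lesssim N$ and let $B$ be a bilinear Fourier multiplier in $x$ with bounded measurable symbol. For step waves $v,w$,
\[
\|B(v^\pm,w^\pm)\|_{L^2_{t,x}}\lesssim A\,\|v\|_{\ell^2}\|w\|_{\ell^2},
\]
where
\begin{itemize}
\item[(i)] $A=L\langle N\rangle^{-1/2}$ if $v$ has frequency $\sim L$, while $w$ and the output have frequency $\sim N$;
\item[(ii)] $A=(LU(N))^{1/2}$ if $v,w$ have frequency $\sim N$ and the output has frequency $\sim L$.
\end{itemize}
\end{lemma}

\begin{proof}
Summing over pairs of intervals, we may assume that both waves are free. Replacing the Fourier transforms of the data by their moduli, we may assume that $B$ is the product followed by a restriction of the output frequency. By Plancherel and Cauchy--Schwarz, $A^2$ is controlled by the supremum over $\tau$ and output frequencies $\xi$ of
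\begin{equation}\label{bipolar}
\int\delta\bigl(\tau\pm H(\eta)\pm H(\xi-\eta)\bigr)\,d\eta\leq\frac{2\pi}{|\xi|}\iint\delta\bigl(\tau\pm H(r_1)\pm H(r_2)\bigr)\,r_1r_2\,dr_1\,dr_2 .
\end{equation}
Here $r_1=|\eta|$ and $r_2=|\xi-\eta|$ range over the frequency supports. In case (i) this is $O(L^2/\langle N\rangle)$. That also proves (ii) when $L\sim N$.

When $L\ll N$, decompose both waves into frequency cubes of side $L$. Each cube interacts with $O(1)$ others, so it suffices to show $\|v^2\|_{L^2_{t,x}}^2\lesssim LU(N)\|v\|_{\ell^2}^4$ for $v$ supported in one cube. This follows from \eqref{bipolar}, since now $|\xi|,r_1,r_2\sim N$ and $r_1$ lies in an interval of length $O(L)$.
\end{proof}

\section{Global well-posedness in the energy space}\label{S:gwp}

We use the following local theory.
\begin{itemize}
\item[(a)] For $u_0\in\dot H^1$ there is a solution $u\in C([-\tau,\tau];\dot H^1)$ with $\nabla u$ in all Strichartz spaces. The time $\tau>0$ depends only on a bound for $\|u_0\|_{\dot H^1}$.
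\item[(b)] On compact intervals of existence, $u$ depends continuously on $u_0$ in $C_t\dot H^1$.
\item[(c)] Solutions in $C(I;\E)$ are unique and conserve energy.
\end{itemize}
For $\beta>0$, see \cite[Section~4]{KOPV} and \cite[Section~3]{KMV}, where \eqref{NLS} is treated as a perturbation of the defocusing energy-critical NLS \cite{CKSTT}. These local arguments use neither coercivity nor the size of $\gamma$. For $\beta=0$ the problem is subcritical, and the next proposition is due to G\'erard \cite{Gerard}. The Gronwall argument below is a variant of \cite[Lemma~4.3]{KOPV}, which works in a smaller space than $\E$.

\begin{proposition}\label{P:gwp}
For every $u_0\in\E$ there is a unique global solution $u\in C(\R;\E)$. It obeys $\nabla u\in L^2_tL^6_x$ and $u\in L^{10}_{t,x}$ on compact time intervals. Each map $u_0\mapsto u(t)$ is a homeomorphism of $\E$.
\end{proposition}

\begin{proof}
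Let $J=\Im(\bar\psi\nabla\psi)$, so that $\partial_tq=-2\nabla\cdot J$. The maps $u\mapsto P\nabla\cdot J$ and $u\mapsto(1-P)q$ are continuous from $\dot H^1$ to $L^2$, because $J,\nabla q\in L^2+L^{3/2}$. Thus the solution in (a) stays in $\E$ and is continuous there, and (b) holds in $\E$. It remains to bound $\|\nabla u\|_2$ on finite time intervals.

Let $g\geq0$ be smooth, with $g(q)=q^2$ for $q\leq1$ and $g$ constant for $q\geq2$. As $q\geq-1$, we have $q^3+g(q)\geq0$. Therefore
\[
\mathcal M:=E(u)+\tfrac\beta6\int g(q)\,dx\geq\tfrac12\|\nabla u\|_2^2 .
\]
We have $g'(q)\psi\in C_tH^1$ and $\partial_t\psi\in C_tH^{-1}$, which justifies the computation
\[
\Bigl|\frac{d}{dt}\int g(q)\,dx\Bigr|=2\Bigl|\int g''(q)\nabla q\cdot J\,dx\Bigr|\lesssim\|\nabla u\|_2^2 .
\]
Hence $|\mathcal M'|\lesssim\mathcal M$, and Gronwall's inequality gives the required bound.
\end{proof}

\section{Trilinear estimates}\label{S:tri}

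Let $w_1,w_2,w_3$ be step waves, at least one of which has bounded support in time. For a fixed choice of conjugations, set
\[
\Lambda(w_1,w_2,w_3)=\iint w_1^\pm w_2^\pm w_3^\pm\,dx\,dt .
\]
Given dyadic $N_1,N_2,N_3$, we write
\[
L=\min_jN_j,\qquad N=\max_jN_j,\qquad\rho=N/L,\qquad K=N+N^{-1}.
\]
Only triples whose two largest members are comparable contribute.

\begin{theorem}\label{T:tri}
For each $\eps>0$ there is $r>2$ so that
\begin{equation}\label{triA}
|\Lambda(P_{N_1}w_1,P_{N_2}w_2,P_{N_3}w_3)|\lesssim N^{-\frac12}K^\eps\rho^{\frac14+\eps}\prod_{j}\|w_j\|_{\ell^r}.
\end{equation}
If $w_1=e^{-itH}f$ is free, then moreover
\begin{equation}\label{triB}
\sum_{N_1\leq\min(N_2,N_3)}|\Lambda(P_{N_1}w_1,P_{N_2}w_2,P_{N_3}w_3)|\lesssim N^{-\frac12}K^\eps\|f\|_2\|w_2\|_{\ell^r}\|w_3\|_{\ell^r}.
\end{equation}
\end{theorem}

The natural scales of the interaction are
\[
a=\frac{H(L)}{\langle N\rangle},\qquad b=LU(N),\qquad\mu=L^2U(N),\qquad\lambda=\frac{U(N)}{U(L)},\qquad\mathsf m=ab^2 .
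\]
Here $a$ and $b$ are radial and angular frequency widths, and $\mu$ is a temporal frequency. Note that
\begin{equation}\label{scales}
a,b\leq L,\quad\mu\leq H(L),\quad\lambda\geq1,\quad\mu=\frac{b^2}{U(N)},\quad\lambda\mu=\frac{b^2}{U(L)},\quad\mathsf m=\frac{\lambda\mu^2}{N}.
\end{equation}

We start with non-resonant interactions. Let $\Omega$ be the sum of the three values of $H$, with signs determined by the conjugations. Let $\Lambda_m$ denote $\Lambda$ with a symbol $m$ in the spatial frequencies inserted.

\begin{lemma}\label{L:far}
Let $w_j=P_{N_j}w_j$ and $R\geq1$. If $|m|\leq1$ and $|\Omega|\gtrsim R\mu$ on the support of $m$, then
\begin{equation}\label{far}
|\Lambda_m(w_1,w_2,w_3)|\lesssim N^{-\frac12}(\rho/R)^{\frac12}\prod_j\|w_j\|_{\ell^2}.
\end{equation}
The factor $\rho^{1/2}$ may be omitted if a wave of frequency $L$ is free. If the frequency supports of the $w_j$ already force $|\Omega|\gtrsim\mu$, then also
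\begin{equation}\label{farcrude}
|\Lambda(w_1,w_2,w_3)|\lesssim\mu^{-\frac14}\prod_j\|w_j\|_{\ell^{8/3}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ be a small multiple of $R\mu$. Then $\Lambda_m(M_\omega w_1,M_\omega w_2,M_\omega w_3)=0$. Thus $\Lambda_m$ is a sum of three terms, each with one factor $w_j-M_\omega w_j$. Estimate that factor by \eqref{mod} with $p=2$, and the other two by Lemma~\ref{L:bil}.

If that factor has one of the two high frequencies, the resulting constant is $\omega^{-1/2}L\langle N\rangle^{-1/2}\sim(NR)^{-1/2}$. If it has the low frequency, the constant is $\omega^{-1/2}(LU(N))^{1/2}\sim(LR)^{-1/2}$, and this term vanishes when the wave is free. For \eqref{farcrude}, take $R=1$ and use instead \eqref{mod} with $p=4$ together with \eqref{Str2}.
\end{proof}

Resonances will occur only for the form $\iint n\,v\,\bar w$, where $n$ has frequency $\sim L$ and $v,w$ have frequency $\sim N$. Until the proof of Theorem~\ref{T:tri}, we let $\Lambda(n,v,w)$ denote this form and put
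\[
\Omega(\xi,\eta)=H(\xi+\eta)-H(\xi)-H(\eta).
\]

\begin{lemma}[Geometry of resonances]\label{L:geom}
There are $c_0,c_1>0$ with the following property. Let $|\xi^1|\sim N$, $|\xi^3|\sim L$, and $|\Omega(\xi^1,\xi^3)|\leq c_0\rho\mu$. Put $\xi^2=\xi^1+\xi^3$. Choose coordinates so that $\xi^1$ lies on the positive $e_1$-axis and $\xi^3\in\operatorname{span}(e_1,e_2)$. Let $A=\operatorname{diag}(a,b,b)$, $\mu_1=\mu_2=\mu$, $\mu_3=\lambda\mu$, and
\[
h_j(y)=\mu_j^{-1}\bigl[H(\xi^j+Ay)-H(\xi^j)-\nabla H(\xi^1)\cdot Ay\bigr].
\]
Then:
\begin{itemize}
\item[(i)] $|\xi^2|\sim N$, $|\xi^3\cdot e_2|\sim b$, and the angle between $\xi^1$ and $\xi^2$ is $O(b/N)$;
\item[(ii)] $|\partial^\alpha h_j(y)|\lesssim_\alpha1$ for $|y|\leq c_1$;
\item[(iii)] $\partial_3h_j(0)=0$, $\partial_3^2h_j(0)\sim1$, and $|\nabla h_2(0)\wedge\nabla h_3(0)|\gtrsim1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r_j=|\xi^j|$ and define $r_*$ by $H(r_*)=H(r_1)+H(r_3)$. Since $\rho\mu=LNU(N)$, we have $r_2\sim r_*\sim N$ and $|r_2-r_*|\lesssim c_0LU(N)^2$. Moreover,
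\[
H(r_1+r_3)-H(r_*)=r_1\bigl(\langle r_1+r_3\rangle-\langle r_1\rangle\bigr)+r_3\bigl(\langle r_1+r_3\rangle-\langle r_3\rangle\bigr)\sim LNU(N).
\]
Thus $r_1+r_3-r_*\sim LU(N)^2$. Also $r_*\geq\max(r_1,r_3)$. For small $c_0$ we conclude that
\[
r_1+r_3-r_2\sim LU(N)^2,\qquad r_2+r_3-r_1\sim L,\qquad r_1+r_2-r_3\sim N .
\]
Heron's formula and the law of cosines now give
\begin{equation}\label{heron}
|\xi^1\wedge\xi^3|\sim Nb,\qquad|\xi^j|+\xi^j\cdot e_1\sim r_j\quad(j=1,2,3).
\end{equation}
This proves (i).

For (ii), note that $h_j(0)=0$, $\nabla h_1(0)=0$, and $\mu_j\sim b^2/U(r_j)$. Suppose first that $N\geq1$, so that $b\sim L$. Derivatives of order at least two of $\mu_jh_j$ are $O(H(r_j)L^2/r_j^2)=O(\mu_j)$. For first derivatives we use
\[
|A(\nabla H(\xi^2)-\nabla H(\xi^1))|\lesssim L^2\sim\mu_2,\qquad|A\nabla H(\xi^3)|+|A\nabla H(\xi^1)|\lesssim H(L)\sim\mu_3 .
\]

Now suppose $N\leq1$, so that $a\sim L$, $b\sim LN$, $\mu_1\sim L^2N$, and $\mu_3\sim LN^2$. In components, write
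\[
H(\xi)=\xi_1+\frac{\xi_2^2+\xi_3^2}{|\xi|+\xi_1}+\bigl(H(\xi)-|\xi|\bigr).
\]
The linear term does not contribute to $h_j$. By \eqref{heron}, all $y$-derivatives of the second term at $\xi^j+Ay$ are $O(b^2/r_j)=O(\mu_j)$, and its gradient vanishes at $\xi^1$. The last term is a symbol of order three. Its $y$-derivatives of order at least two are $O(r_jL^2)=O(\mu_j)$. It contributes $O(L^2N)$ to $\mu_2\nabla h_2(0)$ and $O(LN^2)$ to $\mu_3\nabla h_3(0)$. This proves (ii).

For (iii), write $\nabla H(\xi^j)=\xi^j/g_j$, where
\[
g_j=\frac{r_j}{H'(r_j)}=G(H(r_j))\sim U(r_j),\qquad G(h)=\frac{h}{\sqrt{1+4h^2}} .
\]
Then $\partial_3h_j(0)=0$ and $\partial_3^2h_j(0)=b^2/(g_j\mu_j)\sim1$. Next,
\[
\bigl(\nabla H(\xi^2)-\nabla H(\xi^1)\bigr)\wedge\bigl(\nabla H(\xi^3)-\nabla H(\xi^1)\bigr)=\frac{g_1+g_3-g_2}{g_1g_2g_3}\,\xi^1\wedge\xi^3 .
\]
Put $H_j=H(r_j)$. As $G(h)/h$ is decreasing,
\[
G(H_1)+G(H_3)-G(H_1+H_3)\geq G(H_3)\Bigl[1-\Bigl(\frac{1+4H_3^2}{1+4(H_1+H_3)^2}\Bigr)^{\frac12}\Bigr]\gtrsim U(L)U(N)^2 .
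\]
Since $G'(h)=(1+4h^2)^{-3/2}$, we also have
\[
|g_2-G(H_1+H_3)|\lesssim c_0\rho\mu\langle N\rangle^{-6}\lesssim c_0U(L)U(N)^2 .
\]
Hence $g_1+g_3-g_2\gtrsim g_1g_2g_3$ for small $c_0$. By \eqref{heron} and \eqref{scales},
\[
|\nabla h_2(0)\wedge\nabla h_3(0)|\gtrsim\frac{ab}{\lambda\mu^2}\,Nb=1 .\qedhere
\]
\end{proof}

Fix a small absolute constant $\kappa$. Partition the frequency shell of $v$ into \emph{tiles} $\theta$. Each tile is the product of a radial interval of length $\sim\kappa^2a$ and a spherical cell of diameter $\sim\kappa^2b/N$ and area comparable to the square of that. Since $b^2/N\lesssim a$, for any $\xi^1\in\theta$ the tile lies in $\xi^1+A\{|y|\lesssim\kappa^2\}$. Pick $\xi_\theta\in\theta$ and split the frequency shell of $n$ into the layers
\[
\Gamma_{\theta,j}=\{\eta:\ j\kappa\mu\leq\Omega(\xi_\theta,\eta)<(j+1)\kappa\mu\},\qquad j\in\mathbb Z .
\]
In the setting of Lemma~\ref{L:geom},
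\begin{align}
\Omega(\xi^1+Ay,\xi^3)-\Omega(\xi^1,\xi^3)&=\mu\,[h_2(y)-h_1(y)],\label{Om1}\\
\Omega(\xi^1,\xi^3+Ay)-\Omega(\xi^1,\xi^3)&=\mu\,[h_2(y)-\lambda h_3(y)].\label{Om2}
\end{align}
By \eqref{Om1}, if $|\Omega(\xi,\eta)|\leq c_0\rho\mu$ for one $\xi\in\theta$, then $\Omega(\cdot,\eta)$ varies by at most $\kappa\mu/2$ on $\theta$. For dyadic $1\leq R\leq\rho$ it follows that
\begin{equation}\label{sep}
\xi\in\theta,\quad\eta\in\Gamma_{\theta,j},\quad|j|>R\quad\Longrightarrow\quad|\Omega(\xi,\eta)|\geq\kappa R\mu/2 .
\end{equation}

From now on, constants may depend on $\kappa$. For $|j|\leq\rho$, Lemma~\ref{L:geom} and \eqref{Om1} show that $\theta+\Gamma_{\theta,j}$ lies in a set of the form
\[
\theta^j=\bigl\{|\xi|\sim N:\ |H(\xi)-H(\xi_\theta)-j\kappa\mu|\lesssim H(L),\ \angle(\xi,\xi_\theta)\lesssim b/N\bigr\}.
\]
For fixed $j$, these sets have measure $O(\mathsf m)$ and bounded overlap.

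For a step wave $w$ with data $f_k$, a set $S$, and a normalizing volume $\mathsf v$, write
\[
[w]^{r,s}_{S,\mathsf v}=\mathsf v^{\frac12-\frac1s}\|\hat f_k\|_{\ell^r_kL^s(S)} .
\]
If $|S|\lesssim\mathsf v$ and $s\leq2$, this is $O(\|P_Sw\|_{\ell^r})$.

\begin{lemma}\label{L:tile}
For $|j|\leq\rho$ and $\Gamma=\Gamma_{\theta,j}$, we have $|\Gamma|\lesssim\mathsf m/\lambda$ and
\[
|\Lambda(P_\Gamma n,P_\theta v,w)|\lesssim N^{-\frac12}\,[n]^{r_0,s_0}_{\Gamma,\mathsf m/\lambda}\,[v]^{r_0,s_0}_{\theta,\mathsf m}\,[w]^{r_0,s_0}_{\theta^j,\mathsf m}.
\]
\end{lemma}

\begin{proof}
Put $\xi^1=\xi_\theta$ and let $\eta\in\Gamma$. The component of $\eta$ orthogonal to $\xi^1$ is $O(b)$. The quantity $|\xi^1+\eta|$ lies in a fixed interval of length $O(a)$. As $L^2/N\lesssim a$, the same is true of
\[
\eta\cdot e_1=\frac{|\xi^1+\eta|^2-|\xi^1|^2-|\eta|^2}{2|\xi^1|}.
\]
So $A^{-1}\Gamma$ has bounded diameter. We may therefore replace $\Gamma$ by one of $O(1)$ pieces, contained in $\xi^3+A\{|y|\leq\kappa\}$ for some $\xi^3\in\Gamma$. We may then restrict the frequencies of $w$ to $\xi^2+A\{|y|\leq2\kappa\}$. By \eqref{Om2}, $\lambda|h_3(y)|\lesssim\kappa$ on this piece. Since $|\nabla h_3|\sim1$, the bound on $|\Gamma|$ follows.

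Change variables by $t'=\mu t$ and $x'=A(x-t\nabla H(\xi^1))$. Up to unimodular factors, the free waves making up $v$, $w$, and $n$ become extensions from the parts of
\[
\Sigma_1=\{\tau=h_1(y)\},\qquad\Sigma_2=\{\tau=h_2(y)\},\qquad\Sigma_3=\{\tau/\lambda=h_3(y)\}
\]
within $O(\kappa)$ of the origin. The defining functions have uniformly bounded derivatives. Their gradients at the origin are
\[
(0,-1),\qquad(\nabla h_2(0),-1),\qquad(\nabla h_3(0),-1/\lambda).
\]
By Lemma~\ref{L:geom}(iii), these vectors are uniformly transversal and orthogonal to $(e_3,0)$, and each surface has curvature $\sim1$ in that direction. The implicit function theorem provides uniform parametrizations; for $\Sigma_3$ one solves for $y_1$ or $y_2$. Thus the hypotheses of Theorem~\ref{T:Bej} hold uniformly when $\kappa$ is small.

We have $dx'\,dt'=\mathsf m\mu\,dx\,dt$. Surface measure is comparable to $dy$ on $\Sigma_1$ and $\Sigma_2$, and to $\lambda\,dy$ on $\Sigma_3$. A step wave is bounded pointwise by the supremum of its free constituents. Hence Corollary~\ref{C:vector} gives the claim with constant
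\[
\mathsf m^{\frac32}\,(\mathsf m\mu)^{-1}\,\lambda^{-\frac12}=N^{-\frac12}.\qedhere
\]
\end{proof}

The next lemma is the key to summing over very low frequencies. For dyadic $R\geq2$, let $\Gamma^R_\theta$ be the union of the $\Gamma_{\theta,j}$ with $R/2<|j|\leq R$. Let $\Gamma^1_\theta$ be the union of those with $|j|\leq1$. Then $|\Gamma^R_\theta|\lesssim\mathsf v_R:=R\,\mathsf m/\lambda$ for $R\leq\rho$.

\begin{lemma}\label{L:cones}
Let $L\ll K^{-1}$, $R\leq\rho^{1/2}$, and $1<s<2$. Put $\alpha_\theta=\mathsf v_R^{1/2-1/s}\|\hat f\|_{L^s(\Gamma^R_\theta)}$. There is an absolute constant $C_0$ such that for all $p$ sufficiently large depending on $s$,
\[
\sum_\theta\alpha_\theta^p\lesssim(KR)^{C_0}\|P_Lf\|_2^p .
\]
\end{lemma}

\begin{proof}
Below, $C$ denotes absolute constants. We first show that
\begin{equation}\label{overlap}
|\Gamma^R_\theta\cap\Gamma^R_{\theta'}|\lesssim(KR)^C\,\mathsf v_R\,\bigl(1+|\xi_\theta-\xi_{\theta'}|/L\bigr)^{-\frac12}.
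\end{equation}
Let $X=\nabla H(\xi_\theta)$ and $X'=\nabla H(\xi_{\theta'})$. Then
\[
K^{-2}\lesssim|X|-1\lesssim K,\qquad|X-X'|\gtrsim K^{-1}|\xi_\theta-\xi_{\theta'}| .
\]
Taylor's formula gives $\Omega(\xi_\theta,\eta)=X\cdot\eta-|\eta|+O(KL^2)$. So for $\eta$ in the intersection, $\omega=\eta/|\eta|$ obeys
\[
|X\cdot\omega-1|\leq\delta\quad\text{and}\quad|X'\cdot\omega-1|\leq\delta,\qquad\text{where }\delta\sim KRL .
\]

We claim that the set of such $\omega$ has area $O(K^C\delta^{3/2}|X-X'|^{-1/2})$. This is trivial unless $\delta\ll K^{-2}$. In that case use the coordinates $h=X\cdot\omega/|X|$ and the azimuth $\varphi$ about $X$, so that $d\omega=dh\,d\varphi$. The variable $h$ lies in an interval of length $O(\delta)$, on which $h\gtrsim K^{-1}$ and $\sqrt{1-h^2}\gtrsim K^{-1}$. For fixed $h$,
\[
(X'-X)\cdot\omega=A_1+A_2\cos(\varphi-\varphi_0)\quad\text{with}\quad|A_1|+|A_2|\gtrsim|X-X'|/K .
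\]
This expression is $O(\delta)$ only for a set of $\varphi$ of measure $O((K\delta/|X-X'|)^{1/2})$, which proves the claim. Multiplying by $L^3$ and using $\mathsf v_R\gtrsim RL^4/K$, we obtain \eqref{overlap}.

For $d\geq1$, at most $O(K^Cd^3)$ tiles lie within distance $dL$ of a given one. So for any collection of $M$ tiles, \eqref{overlap} shows that $F=\sum_\theta1_{\Gamma^R_\theta}$ obeys $\|F\|_2^2\lesssim(KR)^C\mathsf v_RM^{11/6}$. Let $\ell=(2/s)'>2$. By H\"older and the bound $F\leq M$, the average over the collection satisfies
\[
\frac1M\sum_\theta\alpha_\theta^s\leq\frac{\|P_Lf\|_2^s\,\|F\|_\ell}{M\,\mathsf v_R^{1/\ell}}\lesssim\|P_Lf\|_2^s\bigl[(KR)^CM^{-\frac16}\bigr]^{\frac1\ell}.
\]
Thus the $M$th largest $\alpha_\theta$ is $O\bigl(\|P_Lf\|_2\min\{1,[(KR)^CM^{-1/6}]^{1/(\ell s)}\}\bigr)$. Summing in $M$ proves the lemma for $p>6\ell s$, with $C_0=6C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tri}]
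For fixed time intervals, the forms below are trilinear in the sequences of data, so we may interpolate. Suppose a form has norm $O(A)$ on $(\ell^2)^3$, with $A\geq(K\rho)^{-C}$, and norm $O((K\rho)^C)$ on $(\ell^{r_0})^3$. Then for any $\eps'>0$ it has norm $O(A(K\rho)^{\eps'})$ on $(\ell^r)^3$, once $r>2$ is close enough to $2$. We take $\eps'$ much smaller than $\eps$, and we may assume $\eps<\frac18$. Decreasing $r$ only weakens an estimate.

\emph{Step 1: Non-resonant signs.} Suppose that all three conjugations agree, or that the wave whose conjugation differs from the other two has frequency at most $N/4$. Then $|\Omega|\gtrsim H(N)\geq\rho^2\mu$. Lemma~\ref{L:far} and interpolation give the constant $N^{-1/2}\rho^{-1/2}(K\rho)^{\eps'}$. This is acceptable for both \eqref{triA} and \eqref{triB}.

In all other cases, after relabeling and conjugating, the form is $\Lambda(n,v,w)$ as above. When $L\ll N$, the wave of lowest frequency is $n$.

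\emph{Step 2: A single low frequency.} For dyadic $1\leq R\leq\rho$, write $\Lambda=\Lambda^{\leq R}+\Lambda^{>R}$, where
\[
\Lambda^{\leq R}=\sum_\theta\sum_{|j|\leq R}\Lambda(P_{\Gamma_{\theta,j}}n,P_\theta v,w).
\]
By Lemma~\ref{L:tile} and Cauchy--Schwarz,
\begin{align*}
|\Lambda^{\leq R}|&\lesssim N^{-\frac12}\Bigl(\sum_{\theta,j}\|P_{\Gamma_{\theta,j}}n\|_{\ell^2}^2\|P_\theta v\|_{\ell^2}^2\Bigr)^{\frac12}\Bigl(\sum_{|j|\leq R}\sum_\theta\|P_{\theta^j}w\|_{\ell^2}^2\Bigr)^{\frac12}\\
&\lesssim N^{-\frac12}R^{\frac12}\|n\|_{\ell^2}\|v\|_{\ell^2}\|w\|_{\ell^2}.
\end{align*}
By \eqref{sep}, the form $\Lambda^{>R}$ obeys \eqref{far}. There are $O((K\rho)^C)$ tiles. Applying Lemma~\ref{L:tile} and \eqref{farcrude} to one tile at a time, we see that both forms have norm $O((K\rho)^C)$ on $(\ell^{r_0})^3$.

Taking $R\sim\rho^{1/2}$ and interpolating proves \eqref{triA}. If $n$ is free, taking $R=1$ gives the constant $N^{-1/2}(K\rho)^{\eps'}$. This handles the $O(\log K)$ terms of \eqref{triB} with $L\gtrsim K^{-1}$.

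\emph{Step 3: Summation over $L\ll K^{-1}$.} Now $n=e^{-itH}f$. Let $R_L$ be the largest dyadic number not exceeding $\rho^{1/2}$. By Step 2, $\Lambda^{>R_L}$ has norm $O(N^{-1/2}\rho^{-1/4}(K\rho)^{\eps'})$, which is summable in $L$.

For $|j|\leq R_L$ we have $|j|\mu\leq L(LN)^{1/2}\leq H(L)$. So all these $\theta^j$ lie in one set $\theta^*$. The sets $\theta^*$ again have measure $O(\mathsf m)$ and bounded overlap. For dyadic $R\leq R_L$, consider
\[
\Lambda_{L,\theta,R}=\Lambda(P_{\Gamma^R_\theta}n,P_\theta v,P_{\theta^*}w).
\]
It obeys two estimates of the form
\begin{equation}\label{two}
|\Lambda_{L,\theta,R}|\lesssim N^{-\frac12}R^{k}\,[n]^{r,s}_{\Gamma^R_\theta,\mathsf v_R}\,[v]^{r,s}_{\theta,\mathsf m}\,[w]^{r,s}_{\theta^*,\mathsf m}.
\end{equation}
The first has $(k,r,s)=(-\frac12,2,2)$. It follows from Lemma~\ref{L:far} and \eqref{sep}, or from Lemma~\ref{L:tile} when $R=1$. The second has $(k,r,s)=(2,r_0,s_0)$ and follows by summing Lemma~\ref{L:tile} over $O(R)$ layers. Interpolating with weight $\frac1{10}$ on the second gives \eqref{two} with $k=-\frac14$, for some fixed $s<2$ and all $r>2$ close to $2$.

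Choose $p$ large, with $C_0/p<\eps$, and define $r$ by $\frac1p+\frac2r=1$. Apply H\"older's inequality in $(L,\theta)$. For $n$, use Lemma~\ref{L:cones} and $\sum_L\|P_Lf\|_2^p\leq\|f\|_2^p$. For the data of $v$ and $w$, use Lemma~\ref{L:MB}, which applies because $\mathsf m\sim L^3U(N)^2/\langle N\rangle$. We obtain
\[
\sum_{L:\,R_L\geq R}\ \sum_\theta|\Lambda_{L,\theta,R}|\lesssim N^{-\frac12}R^{-\frac14}(KR)^\eps\|f\|_2\|v\|_{\ell^r}\|w\|_{\ell^r}.
\]
Summing over $R$ completes the proof of \eqref{triB}.
\end{proof}

\section{Normal form transformation}\label{S:nf}

Let $u$ be a solution as in Proposition~\ref{P:gwp}, and recall $J=\Im(\bar\psi\nabla\psi)$. With summation over repeated indices, we have
\begin{align*}
\partial_tq&=-2\nabla\cdot J,&\partial_tJ_k&=\tfrac12\partial_k(\Delta q-q)-\partial_jS_{jk},\\
i\partial_tu&=-\Delta u+\tfrac12q\psi+\beta q^2\psi,&i\partial_t(q\psi)&=\Delta(q\psi-2u)+F,
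\end{align*}
where
\begin{align*}
S_{jk}&=2\Re(\partial_j\bar u\,\partial_ku)+\delta_{jk}\bigl[(\tfrac14+\beta)q^2+\tfrac23\beta q^3\bigr],\\
F&=-4\nabla\cdot(q\nabla u)+2\bar\psi\,\nabla u\cdot\nabla u+(\tfrac12q^2+\beta q^3)\psi .
\end{align*}
The first line consists of the local conservation laws for mass and momentum. The formula for $q\psi$ follows from $2i\nabla\cdot J=2\bar\psi\Delta\psi-\Delta q+2|\nabla\psi|^2$ and the product rule. As $\nabla\psi\in L^2_{\rm loc}$ and $\psi\in L^{10}_{\rm loc}$ in space-time, mollification justifies these identities in the sense of distributions.

Define
\[
z^{\rm lo}=\tfrac12q-iH^{-1}\nabla\cdot J,\qquad z^{\rm hi}=Uu+\tfrac12(1-U)(q\psi).
\]
Both agree with $Vu$ to first order. Under $\psi\mapsto e^{i\vartheta}\psi$, the first is invariant and the second is multiplied by $e^{i\vartheta}$. Using $HU=-\Delta$ and $U(1-\Delta)=H$, we find
\begin{equation}\label{zeq}
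(i\partial_t-H)z^{\rm lo}=-H^{-1}\partial_j\partial_kS_{jk},\qquad(i\partial_t-H)z^{\rm hi}=\beta U(q^2\psi)+\tfrac12(1-U)F .
\end{equation}
Our normal form is
\[
\zeta=\Z(u):=\jb z,\qquad z:=Pz^{\rm lo}+(1-P)z^{\rm hi}.
\]
Expanding gives $z=Vu+\frac12P|u|^2+\Theta$, where
\[
\Theta=-iPH^{-1}\nabla\cdot\Im(\bar u\nabla u)+\tfrac12(1-P)(1-U)(|u|^2+qu).
\]
Since $Vu+\frac12P|u|^2=\frac12Pq+(1-P)u_1+iUu_2$ and $1-U$ has order $-2$, the map $\Z:\E\to L^2$ is continuous.

To invert $\Z$, we treat $q$ as an independent unknown. Let $\EE=\dot H^1\times L^2_{\rm real}$. For $\bu=(u,q)\in\EE$, write $D\bu=(\nabla u,q)$ and
\[
\|\bu\|_\EE=\|D\bu\|_2,\qquad\sigma(\bu)=\|u\|_6+\|D\bu\|_{L^2+L^3}\lesssim\|\bu\|_\EE .
\]
We embed $\E$ isometrically in $\EE$ by $u\mapsto\bu=(u,q(u))$. The two relations $q=q(u)$ and $\zeta=\Z(u)$ are together equivalent to
\begin{equation}\label{inv}
\bu=\bL\zeta+\bQ(\bu,\bu),
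\end{equation}
where
\begin{align*}
\bL\zeta&=\bigl(V^{-1}\jb^{-1}\zeta,\ 2\Re\jb^{-1}\zeta\bigr),\\
\bQ(\bu,\bu)&=\bigl(-V^{-1}\Theta-\tfrac12P|u|^2,\ (1-P)|u|^2-2\Re\Theta\bigr).
\end{align*}

The components of $D\bL\zeta$ are sums of Mikhlin multipliers applied to $\zeta^\pm$. Conversely, $\zeta$ can be recovered from $D\bL\zeta$ by such multipliers. So $\|D\bL\zeta\|_p\sim\|\zeta\|_p$ for $1<p<\infty$. By density and the dispersive estimate,
\begin{equation}\label{disp}
\lim_{t\to\infty}\sigma(\bL e^{-itH}\phi)=0\quad\text{for every }\phi\in L^2 .
\end{equation}

Replace $|u|^2$ everywhere in $\bQ$ by $2\Delta^{-1}\nabla\cdot\Re(\bar u\nabla u)$. This exhibits $\bQ$ as a real-bilinear map for which $D\bQ(\bu,\bv)$ is a sum of terms $\jb^{-1}m(\nabla)[u^\pm g^\pm]$. Here $m$ is a Mikhlin multiplier and $g$ is a component of $D\bv$. By H\"older and Sobolev,
\begin{equation}\label{Q}
\|\bQ(\bu,\bv)\|_\EE\lesssim\|u\|_6\|D\bv\|_{L^2+L^3},\qquad\|D\bQ(\bu,\bv)\|_{L^3\cap L^6}\lesssim\|u\|_6\|D\bv\|_6 .
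\end{equation}

\begin{lemma}\label{L:inv}
There is $\eps_0>0$ so that for $\zeta\in\mathcal O:=\{\zeta\in L^2:\sigma(\bL\zeta)<\eps_0\}$, equation \eqref{inv} has a unique solution $\bu=\bR(\zeta)$ with $\sigma(\bu)\leq2\eps_0$. The map $\bR:\mathcal O\to\E$ is Lipschitz, and
\begin{equation}\label{R}
\sigma(\bR(\zeta))\leq2\sigma(\bL\zeta),\quad\|\bR(\zeta)-\bL\zeta\|_\EE\lesssim\sigma(\bL\zeta)^2,\quad\|D\bR(\zeta)\|_6\sim\|\zeta\|_6 .
\end{equation}
If $u\in\E$ and $\sigma(\bu)<\eps_0/2$, then $\Z(u)\in\mathcal O$ and $\bu=\bR(\Z(u))$.
\end{lemma}

\begin{proof}
By \eqref{Q}, $\|\bQ(\bu,\bv)\|_\EE\lesssim\sigma(\bu)\sigma(\bv)$. So for small $\eps_0$, the right side of \eqref{inv} is a contraction on the closed subset $\{\sigma\leq2\eps_0\}$ of $\EE$. By the second bound in \eqref{Q}, it preserves the closed condition $\|D\bu\|_6\leq2\|D\bL\zeta\|_6$. All the assertions now follow from \eqref{inv} and \eqref{Q}.
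\end{proof}

By \eqref{zeq}, we have $(i\partial_t-H)\zeta=U\N$, where
\[
\N=-P\jb\frac{\partial_j\partial_k}{|\nabla|^2}S_{jk}+(1-P)\jb\Bigl[\beta q^2\psi+\frac{1-U}{2U}F\Bigr].
\]
For $\zeta\in\mathcal O$, we regard $\N$ as a function of $\zeta$ through $\bu=\bR(\zeta)$.

\begin{lemma}\label{L:N}
We may write $\N(\zeta)=\B(\zeta,\zeta)+\mathcal C(\zeta)$ with the following properties. The map $\B(\zeta,\tilde\zeta)$ is a finite sum of terms
\[
m_0(\nabla)\bigl[(m_1(\nabla)\zeta)^\pm\,(m_2(\nabla)\tilde\zeta)^\pm\bigr]
\]
with Mikhlin multipliers $m_j$. We have $\mathcal C(0)=0$. If $\zeta,\tilde\zeta\in\mathcal O\cap L^6$ have $L^2$ norm at most $B$, and $A=\|\zeta\|_6+\|\tilde\zeta\|_6$, then
\begin{equation}\label{cubic}
\|\mathcal C(\zeta)-\mathcal C(\tilde\zeta)\|_2\lesssim_BA\,\|\zeta-\tilde\zeta\|_6+A^2\|\zeta-\tilde\zeta\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
In the term $(1-P)\jb(q^2\psi)$, insert $\Delta^{-1}\nabla\cdot\nabla$ and use
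\[
\nabla(q^2\psi)=q\bigl[(3|\psi|^2-1)\nabla u+2\psi^2\nabla\bar u\bigr].
\]
Up to conjugation of factors, $\N$ is then a sum of Mikhlin multipliers applied to
\[
gg',\qquad ugg',\qquad u^2q\nabla u,\qquad\jb^{-1}(q^3),\qquad\jb^{-1}(q^3u),
\]
where $g,g'$ are components of $D\bu$. By \eqref{inv}, $g=l+e$, where $l$ is a component of $D\bL\zeta$ and $e$ is a component of $D\bQ(\bu,\bu)$. The products $ll'$ make up $\B$. The remaining terms obey
\begin{gather*}
\|gg'-ll'\|_2\leq\|e\|_3\|g'\|_6+\|l\|_6\|e'\|_3,\qquad\|ugg'\|_2\leq\|u\|_6\|g\|_6\|g'\|_6,\\
\|u^2q\nabla u\|_2\leq\|u^2\|_\infty\|q\|_3\|\nabla u\|_6,\qquad\|q^3\|_{\frac65}+\|q^3u\|_{\frac65}\leq\|q\|_6^2\bigl(\|q\|_2+\|q\|_3\|u\|_6\bigr),
\end{gather*}
and $\jb^{-1}$ maps $L^{6/5}$ to $L^2$.

Let $d=\|\zeta-\tilde\zeta\|_6+A\|\zeta-\tilde\zeta\|_2$. The factors $u\in L^6$ and $q\in L^2\cap L^3$ have size $O_B(1)$ and increments $O_B(\|\zeta-\tilde\zeta\|_2)$. For the $L^3$ norm this uses $\|q\|_3\lesssim\|q\|_2+\|\nabla q\|_{L^2+L^{3/2}}$. By \eqref{inv}, \eqref{Q}, and \eqref{R}, the factors $g,l\in L^6$ and $e\in L^3$ have size $O(A)$ and increments $O(d)$. The same holds for $u^2\in L^\infty$, by the inequality $\|f\|_\infty^2\lesssim\|f\|_6\|\nabla f\|_6$. Each term contains two factors of this second kind, so its increment is $O_B(Ad)$.
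\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S:T1}

Fix $r>2$ as in Theorem~\ref{T:tri} with $\eps=\frac1{24}$. Let $X_T$ be the Banach space of continuous $\zeta:[T,\infty)\to L^2$ with finite norm
\[
\|\zeta\|_{X_T}=\sup_{t\geq T}\|\zeta(t)\|_2+\sup\Bigl(\sum_k\bigl\|U^{-\frac13}\bigl[e^{it_{k+1}H}\zeta(t_{k+1})-e^{it_kH}\zeta(t_k)\bigr]\bigr\|_2^{r'}\Bigr)^{\frac1{r'}} .
\]
The second supremum is over finite increasing sequences in $[T,\infty)$. The low-frequency weight acts only on increments, so it imposes no condition on free waves. For $\zeta\in X_T$, the limit of $e^{itH}\zeta(t)$ as $t\to\infty$ exists in $L^2$.

Since $r'<2$, the embedding of functions of bounded $r'$-variation into the atomic space $U^2$ (see \cite{KT} and \cite[Corollary~2.6]{HHK}) gives
\begin{equation}\label{atoms}
\zeta=e^{-itH}\phi+U^{\frac13}\sum_lc_lw_l,\qquad\|\phi\|_2+\sum_l|c_l|\lesssim\|\zeta\|_{X_T},
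\end{equation}
where the $w_l$ are step waves with $\|w_l\|_{\ell^2}\leq1$. By \eqref{Str2}, $X_T$ embeds in $L^2_tL^6_x\cap L^{8/3}_tL^4_x$.

For $t_0\in\{T,\infty\}$, let $\D f(t)=-i\int_{t_0}^te^{-i(t-s)H}Uf(s)\,ds$. The duality between $\ell^{r'}$ and $\ell^r$ gives
\begin{equation}\label{dual}
\|\D f\|_{X_T}\lesssim\sup_w\Bigl|\int\langle f,U^{\frac23}w\rangle\,dt\Bigr|\lesssim\|f\|_{L^1_tL^2_x}.
\end{equation}
Here $w$ runs over step waves with bounded support in $[T,\infty)$ and $\|w\|_{\ell^r}\leq1$. If $f$ is locally integrable in time and the supremum is finite, then the improper integral for $t_0=\infty$ converges.

\begin{proposition}\label{P:bil}
Uniformly in $T$,
\begin{equation}\label{bilX}
\|\D\B(\zeta,\tilde\zeta)\|_{X_T}\lesssim\|\zeta\|_{X_T}\|\tilde\zeta\|_{X_T}.
\end{equation}
If $\zeta^0=e^{-itH}\zeta_+$ with $\zeta_+\in L^2$, then the norms on $X_T$ of $\D\B(\zeta^0,\cdot)$ and $\D\B(\cdot,\zeta^0)$ tend to zero as $T\to\infty$.
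\end{proposition}

\begin{proof}
The map $\B$ is bounded from $(L^{8/3}_tL^4_x)^2$ to $L^{4/3}_tL^2_x$. So we may insert \eqref{atoms} in \eqref{dual} and decompose dyadically. The multipliers $m_j$ can be absorbed in the data. We are left with forms $\Lambda$ in which the test wave carries the weight $U^{2/3}$, and each input either is free or carries the weight $U^{1/3}$.

If a free input has the lowest frequency, \eqref{triB} bounds the total by
\[
\sum_NU(N)^{\frac23}N^{-\frac12}K^{\frac1{24}}\lesssim1 .
\]
Otherwise the weights supply the factor $U(L)^{1/3}U(N)^{1/3}$, and \eqref{triA} bounds the total by
\[
\sum_N\sum_{L\leq N}U(L)^{\frac13}U(N)^{\frac13}N^{-\frac12}K^{\frac1{24}}\rho^{\frac7{24}}\lesssim\sum_NU(N)^{\frac23}\langle N\rangle^{\frac7{24}}N^{-\frac12}K^{\frac1{24}}\lesssim1 .
\]
This proves \eqref{bilX}.

By \eqref{bilX} and density, it suffices to prove the last claim when $\hat\zeta_+\in C_c^\infty(\R^3\setminus\{0\})$. Then $\|m_j(\nabla)\zeta^0(t)\|_\infty\lesssim t^{-3/2}$, and the $L^1_tL^2_x$ bound in \eqref{dual} applies.
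\end{proof}

\begin{proposition}\label{P:fix}
Let $\zeta_+\in L^2$ and $\zeta^0=e^{-itH}\zeta_+$. There are $\delta,T_0>0$ so that the following hold whenever $T\geq T_0$, $t_0\in\{T,\infty\}$, and $\|\phi-\zeta_+\|_2\leq\delta$.
\begin{itemize}
\item[(i)] The equation
\begin{equation}\label{duh}
\zeta=e^{-itH}\phi+\D\N(\zeta)
\end{equation}
has a unique solution in $\mathbb B_T=\{\|\zeta-\zeta^0\|_{X_T}\leq2\delta\}$. It is a Lipschitz function of $\phi$.
\item[(ii)] The global solution to \eqref{NLS} with $\bu(T)=\bR(\zeta(T))$ obeys $\bu(t)=\bR(\zeta(t))$ for all $t\geq T$. With $\phi_+=\lim_{t\to\infty}e^{itH}\zeta(t)$,
\begin{equation}\label{scat3}
\lim_{t\to\infty}\|\bu(t)-\bL e^{-itH}\phi_+\|_\EE=0 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{disp}, for small $\delta$ and large $T$, every $\zeta\in\mathbb B_T$ obeys $\sigma(\bL\zeta(t))<\eps_0/4$ for all $t\geq T$. Also $\|\zeta\|_{L^2_tL^6_x}\lesssim\delta+o(1)$, where $o(1)$ refers to $T\to\infty$. By Proposition~\ref{P:bil}, \eqref{cubic}, and \eqref{dual},
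\[
\|\D\N(\zeta)-\D\N(\tilde\zeta)\|_{X_T}\lesssim_{\|\zeta_+\|_2}(\delta+o(1))\|\zeta-\tilde\zeta\|_{X_T}\quad\text{on }\mathbb B_T,
\]
and $\|\D\N(\zeta^0)\|_{X_T}=o(1)$. Choose $\delta$ and then $T_0$ so that the Lipschitz constant is at most $\frac14$ and the last norm is at most $\delta/2$. The contraction mapping theorem gives (i).

Suppose $\bu=\bR(\zeta)$ on $[T,t_1]$. Then $\sigma(\bu(t_1))<\eps_0/2$. By Lemma~\ref{L:inv}, on a short interval $I=[t_1,t_2]$ we have $\bu=\bR(\tilde\zeta)$ with $\tilde\zeta=\Z(u)$. Proposition~\ref{P:gwp} and the bound $\|q\|_6\lesssim\|u\|_6(1+\|u\|_\infty)$ give $D\bu\in L^2_tL^6_x(I)$. So by \eqref{R}, $\tilde\zeta$ belongs to $Y:=C_tL^2_x\cap L^2_tL^6_x(I)$.

Both $\zeta$ and $\tilde\zeta$ solve $(i\partial_t-H)\zeta=U\N(\zeta)$ on $I$, with the same value at $t_1$. We have
\[
\|\B(\zeta,\tilde\zeta)\|_{L^1_tL^2_x(I)}\lesssim|I|^{\frac14}\|\zeta\|_Y\|\tilde\zeta\|_Y .
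\]
Together with \eqref{Str} and \eqref{cubic}, this gives $\|\zeta-\tilde\zeta\|_Y\leq\frac12\|\zeta-\tilde\zeta\|_Y$ once $I$ is short enough. So $\bu=\bR(\zeta)$ on $I$, and by continuity on all of $[T,\infty)$. Finally, \eqref{scat3} follows from \eqref{disp} and \eqref{R}.
\end{proof}

We can now prove the existence part of Theorem~\ref{T1}. Given $u_+\in\HH$, put $\zeta_+=\jb Vu_+$, so that
\[
\bL\zeta^0=(\ulin,2\Re\ulin).
\]
Apply Proposition~\ref{P:fix} with $T=T_0$, $t_0=\infty$, and $\phi=\zeta_+$. We obtain $\zeta$ and a global solution $u$ for which \eqref{scat3} holds with $\phi_+=\zeta_+$. In particular, \eqref{scat1} holds.

To deduce \eqref{scat2}, we argue as in \cite[Section~6]{KMV}. Write $w=\ulin(t)$ and $k=\frac12\jb^{-2}|w|^2$. Then
\[
q(w-k)-2\Re w=U^2|w|^2-2k\Re w+k^2 .
\]
Sobolev embedding gives
\[
\|\nabla k\|_2+\|U^2|w|^2\|_2\lesssim\|w\|_6\|\nabla w\|_2,\qquad\|k\|_3+\|k\|_4\lesssim\|w\|_6^2 .
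\]
As $\|w\|_6\to0$, we see that \eqref{scat2} is equivalent to \eqref{scat3}.

We turn to uniqueness. The hypothesis \eqref{scat1} does not by itself prevent part of $\|q\|_2$ from drifting to frequency zero. We rule this out by equipartition of energy.

\begin{lemma}\label{L:equi}
If a solution $\tilde u\in C(\R;\E)$ obeys \eqref{scat1}, then $\sigma(\tilde\bu(t))\to0$ and
\[
\liminf_{t\to\infty}\|\Z(\tilde u(t))-\zeta^0(t)\|_2=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{scat1} and \eqref{disp}, $\tilde u$ is bounded in $\dot H^1$ for $t\geq0$, $\|\tilde u\|_6\to0$, and $\|\nabla\tilde u\|_{L^2+L^3}\to0$. Considering $|\tilde u|\leq1$ and $|\tilde u|>1$ separately, we find that $q=q(\tilde u)$ obeys
\[
\|q\|_3\lesssim\|q\|_2^{\frac12}\|\tilde u\|_6^{\frac12}+\|\tilde u\|_6^2 .
\]
Energy conservation now shows that $\|q\|_2$ is bounded for $t\geq0$. Hence $\|q\|_3\to0$, and so $\sigma(\tilde\bu)\to0$.

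Write $\Z(\tilde u)-\zeta^0=y=y_1+iy_2$. By \eqref{inv} and \eqref{Q}, $y$ is bounded in $L^2$ and $\bL y=\tilde\bu-\bL\zeta^0+o(1)$ in $\EE$. The first component of this relation gives
\begin{equation}\label{half}
\|Uy_1(t)\|_2+\|y_2(t)\|_2\to0 .
\end{equation}
Let $f=(i\partial_t-H)y$. Since $S_{jk}$ is bounded in $L^1$, \eqref{zeq} gives $|\hat f(t,\xi)|\lesssim|\xi|$ for $|\xi|\leq1$ and $t\geq0$.

Fix $\ell\in(0,1)$ and let $S$ be large. Let $\Pi_0$ and $\Pi$ be the projections onto $\{|\xi|\leq S^{-1/2}\}$ and $\{S^{-1/2}<|\xi|\leq\ell\}$, respectively. For $t\leq2S$, Duhamel's formula gives
\[
\|\Pi_0y(t)\|_2\leq\|\Pi_0y(0)\|_2+O(S\cdot S^{-\frac54})=o(1)\quad\text{as }S\to\infty .
\]
Next, $\partial_ty_1=Hy_2+\Im f$ and $\partial_ty_2=-Hy_1-\Re f$. Therefore
\[
\frac{d}{dt}\langle H^{-1}\Pi y_1,y_2\rangle=\|\Pi y_2\|_2^2-\|\Pi y_1\|_2^2+O(\ell^{\frac32}),
\]
while the pairing on the left is $O(S^{1/2})$. Average over $[S,2S]$. Use \eqref{half} for $y_2$ and for the frequencies of $y_1$ above $\ell$. We obtain
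\[
\limsup_{S\to\infty}\frac1S\int_S^{2S}\|y(t)\|_2^2\,dt\lesssim\ell^{\frac32}.
\]
As $\ell$ is arbitrary, the lemma follows.
\end{proof}

Let $\tilde u$ be any solution obeying \eqref{scat1}, and put $\tilde\zeta=\Z(\tilde u)$. By Lemma~\ref{L:equi}, there is $T\geq T_0$ with
\[
\sigma(\tilde\bu(T))<\eps_0/2\quad\text{and}\quad\|\tilde\zeta(T)-\zeta^0(T)\|_2\leq\delta .
\]
Apply Proposition~\ref{P:fix} with $t_0=T$ and $\phi=e^{iTH}\tilde\zeta(T)$. Part (ii) and Lemma~\ref{L:inv} identify the resulting solution of \eqref{duh} with $\tilde\zeta$. Thus $\tilde\zeta\in\mathbb B_T$ and $e^{itH}\tilde\zeta(t)$ converges. By Lemma~\ref{L:equi}, the limit is $\zeta_+$.

It follows that $\tilde\zeta$ solves \eqref{duh} with $t_0=\infty$ and $\phi=\zeta_+$. The restriction to $[T,\infty)$ of the function $\zeta$ constructed above also lies in $\mathbb B_T$ and solves this equation. Hence $\tilde\zeta=\zeta$ on $[T,\infty)$, and $\tilde u(T)=u(T)$. By Proposition~\ref{P:gwp}, $\tilde u=u$. This completes the proof of Theorem~\ref{T1}.\qed

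\section{Proof of Theorem~\ref{T2}}\label{S:T2}

We identify $\HH$ with $L^2$ through $\zeta_+=\jb Vu_+$. Clearly $W_+(0)=0$. By \eqref{scat3} and the equivalence $\|\bL\zeta\|_\EE\sim\|\zeta\|_2$, the solution determines $\zeta_+$. So $W_+$ is injective.

Fix $\zeta_+$, and let $\delta$ and $T_0$ be as in Proposition~\ref{P:fix}. For $\|\phi-\zeta_+\|_2\leq\delta$, solve \eqref{duh} with $T=T_0$ and $t_0=\infty$. By \eqref{scat3} and Theorem~\ref{T1}, $W_+(\phi)$ is obtained by evolving $\bR(\zeta(T_0))$ back to time zero. Each step depends continuously on $\phi$, so $W_+$ is continuous.

Now let $u$ be the solution with $u(0)=W_+(\zeta_+)$. Choose $T\geq T_0$ so that
\[
\sigma(\bu(T))<\eps_0/2\quad\text{and}\quad\|e^{iTH}\Z(u(T))-\zeta_+\|_2<\delta .
\]
By Proposition~\ref{P:gwp}, both inequalities persist for solutions $\tilde u$ with $\tilde u(0)$ near $u(0)$ in $\E$. Apply Proposition~\ref{P:fix} with $t_0=T$ and $\phi=e^{iTH}\Z(\tilde u(T))$. It shows that $\tilde u$ obeys \eqref{scat3} for some $\phi_+$ depending continuously on $\tilde u(0)$. By Theorem~\ref{T1}, $\tilde u(0)=W_+(\phi_+)$. Thus the range of $W_+$ is open and $W_+^{-1}$ is continuous.\qed

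\end{document}
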